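\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\pf}{\noindent{\it Proof.~}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf Driven interfaces at depinning are rougher}
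\smallskip
\centerline{\Large\bf than the Narayan--Fisher prediction}
\bigskip\bigskip

{\narrower
\noindent{\bf Abstract.}
We consider the quenched Edwards--Wilkinson equation in a cube of $\Z^d$, $d=2,3$, with nearest neighbour elasticity, a Gaussian pinning force of finite range and Dirichlet boundary condition. Narayan and Fisher predicted that the width of the interface at depinning scales with the exponent $(4-d)/3$. We prove that the roughness exponent, defined as the upper scaling index of the width, is strictly larger. In particular the width is not of order $L^{(4-d)/3}$ times a slowly varying function. We also show that along a sequence of scales the width exceeds $L^{(4-d)/3}$ by a factor $\exp(c\sqrt{\log L})$, and by a power of $L$ if the exponent is less than one.

\bigskip
\noindent\textit{Mathematics Subject Classifications (2020)}: 60K37; 60K35; 82C44; 35R60.

\bigskip
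\noindent\textit{Key words and phrases}: Quenched Edwards--Wilkinson equation; depinning; roughness exponent; comparison principle; H\"older regularity; relative entropy.
\par}

\section{Introduction and main results}

The standard model of an elastic interface driven through a random medium is the quenched Edwards--Wilkinson equation
\begin{equation}\label{qew}
\partial_tu(t,x)=\Delta u(t,x)+F-\xi_x(u(t,x)),
\end{equation}
where $x\in\Z^d$, $\Delta v(x)=\sum_{y\sim x}(v(y)-v(x))$, $F$ is the driving force and $\xi$ is a random pinning force. Its depinning transition was analysed by the renormalization group in Nattermann \textit{et al.} \cite{NSTL} and in Narayan and Fisher \cite{NF}. Both found that at the threshold an interface of side $L$ has width $L^{\zeta_0}$, where
\[
\zeta_0=\frac{4-d}{3},
\]
and it was argued in \cite{NF} that this value is exact. The two-loop computation of Chauve \textit{et al.} \cite{CLW} later gave a positive correction. Simulations by Rosso \textit{et al.} \cite{RHK} give $0.753$ for $d=2$ and $0.355$ for $d=3$, in agreement with the three-loop estimates of Semeikin and Wiese \cite{SW}. None of these results is rigorous. A survey is given in Wiese \cite{W}.

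The mathematical work on \eqref{qew} has concentrated on the two phases. Pinning at small force is proved in Dirr \textit{et al.} \cite{DDS}, its absence at large force in Coville \textit{et al.} \cite{CDL}, and ballistic motion in Bodineau and Teixeira \cite{BT} and Dondl and Scheutzow \cite{DS}; see Fischer and Ingmanns \cite{FI} for a recent account. Roughness is better understood in the equilibrium problem, where the interface minimizes its energy; see Dembin \textit{et al.} \cite{DEHP}. The closest result to ours is that of Dembin, Elboim and Peled \cite{DEP}. They prove that for a Brownian potential, that is, a white noise force, the minimizer has height of order exactly $L^{\zeta_0}$ when $d\le3$. To our knowledge it has remained open whether the driven interface has the same exponent.

We show here that it does not when $d=2,3$. Some notation is needed for the statement. For $z\in\Z^d$ and an integer $t\ge1$ let $\La_t(z)=\{x\in\Z^d:|x-z|\le t\}$ be the cube of radius $t$, where $|\cdot|$ is the maximum norm, and let $\La_t=\La_t(0)$. For $B=\La_t(z)$ put $\partial B=\{x:|x-z|=t\}$ and $B^\circ=B\setminus\partial B$. The numbers $1,2,4,8,\dots$ are called \emph{scales}. The next condition is in force throughout.

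\begin{condition}\label{c}
We have $d\in\{2,3\}$ and $\xi_x(y)=\int\kappa(y-s)\,dW_x(s)$. Here the $W_x$ are independent two-sided Brownian motions, and $\kappa\ge0$ is smooth, supported in $[0,1]$ and not identically zero.
\end{condition}

\begin{definition}
A function $v$ on a cube $B$ is a supersolution if
\begin{equation}\label{sup}
\Delta v(x)+F\le\xi_x(v(x)),\qquad x\in B^\circ.
\end{equation}
The pinned state $u_B[\varphi]$ is the least supersolution with $v\ge\varphi$ on $\partial B$. We write $u_L=u_{\La_L}[0]$.
\end{definition}

The pinned state exists by Lemma \ref{basic}. It is the first equilibrium that \eqref{qew} meets when the interface is started far below it and held at zero on the boundary. Its mean square width is
\[
\sigma(L)^2=\frac1{|\La_L|}\sum_{x\in\La_L}\Var u_L(x).
\]
In law, a change of $F$ only adds to $u_L$ a deterministic profile whose curvature balances the change. So the interface places itself at the threshold, and $\sigma(L)$ does not depend on $F$. We define the \emph{roughness exponent} by
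\[
\zeta=\inf\Big\{a:\ \text{for some $C$, }\ \frac{\sigma(R)}{\sigma(r)}\le C\Big(\frac Rr\Big)^a\ \text{ for all scales } r\le R\Big\}.
\]
This is the upper Matuszewska index of $\sigma$; see \cite[Chapter 2]{BGT}. It is defined without any scaling hypothesis.

\begin{theorem}\label{t1} (Strict inequality)
We have $\zeta>(4-d)/3$.
\end{theorem}

If $\sigma(L)$ is comparable to $L^a$ times a slowly varying function, then $\zeta=a$ by Potter's bounds \cite[Theorem 1.5.6]{BGT}. This gives the following consequence.

\begin{corollary} (Failure of Narayan--Fisher scaling)
Suppose that $\ell$ is slowly varying and that $\sigma(L)/(L^a\ell(L))$ is bounded away from $0$ and $\infty$. Then $a>(4-d)/3$.
\end{corollary}

The second theorem bounds the width itself. For a scale $L$ let
\[
D(L)=1\vee\max\{\sigma(r)r^{-\zeta_0}:\ r\le L\text{ a scale}\}.
\]

\begin{theorem}\label{t2} (Growth of the width)
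(i) There is $c>0$ such that $D(L)\ge\exp(c\sqrt{\log L})$ for all large scales $L$.

(ii) If $\zeta<1$, there is $c>0$ such that $D(L)\ge L^c$ for all large scales $L$.
\end{theorem}

We do not prove that $\sigma$ is regularly varying, nor that $\zeta<1$, although both are expected. Without an assumption of this kind our bound on $D(L)$ is the one in (i), which beats every power of $\log L$ but is not a power of $L$.

Both theorems follow from one inequality. For $\alpha\in(0,1/4]$ put
\[
f(s)=s^\alpha\vee s^{1-\alpha},\qquad s>0.
\]
Given $C_0\ge1$ and a scale $L$, call a scale $\rho\in[L^{1/2},L^{3/4}]$ \emph{regular} if
\begin{equation}\label{reg}
\sigma(t)\le C_0\,\sigma(\rho)f(t/\rho)\qquad\text{for all scales }t\le L.
\end{equation}

\begin{theorem}\label{t3} (Gain from regular scales)
For each $\alpha$ and $C_0$ there is $c>0$ with the following property. If $L$ is a large scale, $D(L)\le L$, and there are $n$ regular scales, then
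\[
\sigma(L)\ge c\,e^{cn}L^{\zeta_0}/D(L).
\]
\end{theorem}

For $n=0$ this is a bound of the type of Chayes \textit{et al.} \cite{CCFS} and Wehr and Aizenman \cite{WA}, which was applied heuristically to depinning in \cite{NF}. We use it in a martingale form, as in Newman and Piza \cite{NP}. Such a bound improves when one can tell in advance which variables will not matter, an idea familiar from O'Donnell and Servedio \cite{OS}. In our problem the pinned state, unlike an energy minimizer, is not affected by a change of $\xi$ at heights where it rests neither before nor after the change. We show that at each regular scale the medium surrounding a site has a fixed chance of forbidding a given height at that site.

Section 2 develops comparison, moment and regularity estimates for pinned states. Theorem \ref{t3} is proved in Section 3, and Theorems \ref{t1} and \ref{t2} are deduced from it in Section 4.

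\textit{Notation:} We write $\|v\|_B=\max_B|v|$, $\osc_Bv=\max_Bv-\min_Bv$ and $Z_t=\|u_t\|_{\La_t}$. The $L^p(\PP)$ norm is $\|\cdot\|_p$. The discrete harmonic function on $B$ equal to $\varphi$ on $\partial B$ is $T_B\varphi$. The inverse of $-\Delta$ on $B^\circ$ with zero boundary values is $G_B$, and $\tau_B=G_B1$. The Brownian motion $W_x$ is called the \emph{column} at $x$, and $\mathcal F(S)$ is the completed $\sigma$-field of the columns in $S$. Constants $c,C>0$ may depend on $d,\kappa,\alpha,C_0$, but not on $F$ or on the scales. Rescaled lattice functions are interpolated multilinearly. In compactness arguments we pass to subsequences freely and omit the index.

\section{Pinned states with boundary conditions}

By an \emph{environment} we mean a family of continuous functions $\xi_x$ with $\xi_x(y)=o(|y|)$ at infinity. The field in Condition \ref{c} is almost surely an environment. Parts (a) and (b) below, and Lemmas \ref{holder} and \ref{harnack}, are deterministic.

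\begin{lemma}\label{basic}
(a) The state $u_B[\varphi]$ exists, equals $\varphi$ on $\partial B$, and satisfies \eqref{sup} with equality. It is nondecreasing in $\varphi$ and nonincreasing in $\xi$.

(b) If $u$ is a pinned state on a cube containing $B$, then $u=u_B[u]$ on $B$.

(c) Let $\varphi$ and $g$ be deterministic. The pinned state with force $F+g(x)$ and boundary values $\varphi$ has the law of $u_B[0]+T_B\varphi+G_Bg$.

(d) We have $\sigma(t)>0$, and $\|Z_t\|_p\le C(t,p)\E Z_t<\infty$ uniformly in $F$.
\end{lemma}

\pf
(a) Let $b=\|\varphi\|_{\partial B}$. For large $M$ the function $b+M\tau_B$ is a supersolution. Suppose that $v\ge\varphi$ on $\partial B$, that $v$ is a supersolution, and that $m=-\min v>b$. Then $v\wedge(-b)$ equals $-b$ on $\partial B$ and has Laplacian at most $|F|+\max_{x\in B,|y|\le m}|\xi_x(y)|=o(m)$. The maximum principle now bounds $m$. Minima and limits of supersolutions are supersolutions, so there is a least one. If it satisfied a strict inequality at some site, it could be lowered there. Monotonicity is immediate from the definition.

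(b) We have $u_B[u]\le u$, and replacing $u$ by $u_B[u]$ on $B$ leaves a supersolution.

(c) Subtract $\psi=T_B\varphi+G_Bg$ and note that $(\xi_x(\cdot+\psi(x)))_x$ has the law of $\xi$.

(d) If $u_t$ were deterministic, so would be $\xi_x(u_t(x))=\Delta u_t(x)+F$, which is impossible. The bounds in (a) and the Gaussian tails of $\max_{|y|\le m}|\xi_x(y)|$ give all moments. By (c), $\|Z_t\|_p$ and $\E Z_t$ are both comparable to $1+|F|$ for fixed $t$.
\qed

The monotonicity in (a) is the static form of Middleton's no-passing rule \cite{M}, and (c) is the statistical tilt symmetry used in \cite{NF,DEHP,DEP}. Our first estimate turns a first moment into all moments by Schwarz's alternating method.

\begin{lemma}\label{mom}
Suppose that $\E Z_t\le w(t)$ for all scales $t\le L$, where $w(t)/t^\alpha$ is nondecreasing. Then $\|Z_t\|_p\le C_pw(t)$ for these $t$ and all $p\ge1$.
\end{lemma}

\pf
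Fix a large scale $K$, let $t\ge4K^{10}$ and put $s=t/K^{10}$. We claim that, with $C_1$ depending only on $d$,
\begin{equation}\label{rec}
\PP(y<Z_t\le2y)\le K^{C_1}\PP(Z_{t/K}>y/2)+K^{C_1}\PP(Z_s>y/K^{C_1})^2,\qquad y>0.
\end{equation}
We treat the case $\min u_t<-y$. The case $\max u_t>y$ is the same with the inequalities reversed, by Lemma \ref{basic}(b).

Let $\mathcal G$ be the family of cubes of radius $s$ in $\La_t$ with centres in $(s/2)\Z^d$. For each $z\in\La_t$ one of them contains $\La_{s/2}(z)\cap\La_t$. Given $B_0\in\mathcal G$ with centre $z_0$, list the cubes of $\mathcal G$ disjoint from $B_0$, and repeat the list $C'K^{20}$ times to get $B_1,\dots,B_N$. Let $\varphi_0=-2y$ on $\La_t^\circ$ and $\varphi_0=0$ on $\partial\La_t$. Let $\varphi_i=T_{B_i}\varphi_{i-1}$ on $B_i$ and $\varphi_i=\varphi_{i-1}$ elsewhere.

Run a simple random walk from $z$ until it leaves $B_N^\circ$, then until it leaves $B_{N-1}^\circ$, and so on. Then $-\varphi_N(z)/(2y)$ is the probability that it does not end on $\partial\La_t$. If $|z-z_0|\ge t/(2K)$, the walk comes within $4s$ of $z_0$ before reaching $\partial\La_t$ with probability at most $1/9$. Indeed, the upper limit of this probability as $K\to\infty$ is at most $1/10$ for $d=2$ and is $0$ for $d=3$. Until that happens, each pass through the list moves the walk a distance $s/2$ or takes it to $\partial\La_t$. The expected number of such moves is at most $C(t/s)^2$. So for large $C'$ we have $\varphi_N(z)\ge-y/4$ whenever $|z-z_0|\ge t/(2K)$.

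Put $\delta=y/(4N)$. Call a cube of $\mathcal G$ bad if, for some $B_0$ and $i$, it equals $B_i$ and the inequality
\[
u_{B_i}[\varphi_{i-1}-(i-1)\delta]\ge\varphi_i-i\delta
\]
fails somewhere on it. By Lemma \ref{basic}(c) a cube is bad with probability at most $K^C\PP(Z_s>y/K^C)$. Disjoint cubes are independent, so the last term in \eqref{rec} bounds the probability of two disjoint bad cubes. If there are no such cubes, choose $B_0$ meeting every bad cube. Induction on $i$ gives $u_t\ge\varphi_i-i\delta$. Hence $u_t(z)\ge-y/2$ for $|z-z_0|\ge t/(2K)$. Let $B\subset\La_t$ be a cube of radius $t/K$, determined by $z_0$, that contains $\La_{t/(2K)}(z_0)\cap\La_t$. Then $\min u_B[-y/2]\le\min u_t<-y$. This accounts for the first term, and \eqref{rec} is proved.

We now show by induction on $t$ that
\[
\PP(Z_t>Mw(t))\le\Phi(M):=\eta(M_0/M)^p,\qquad M\ge M_0.
\]
For $M\ge K^{C_1}M_0$, summing \eqref{rec} over $y=2^iMw(t)$, $i\ge0$, gives the upper bound
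\[
2K^{C_1}\big[(2K^{-\alpha})^p+\eta K^{2pC_1}\big]\Phi(M).
\]
This is at most $\Phi(M)$ if $K^\alpha\ge4$, $p$ is large, and then $\eta$ is small. Finally take $M_0$ so large that Markov's inequality covers $M\le K^{C_1}M_0$ and Lemma \ref{basic}(d) covers $t<4K^{10}$.
\qed

We next study regularity around a marked point. The method is compactness, as in Avellaneda and Lin \cite{AL}, combined with comparison against quadratic boundary data, as in Caffarelli \textit{et al.} \cite{CSW}. It will matter later that no large cube containing the marked point is used.

A \emph{frame} consists of a site $x_0$, a height $h\in\R$, a scale $r$ and a number $H>0$. For $B=\La_t(z)$ set
\[
\lambda(B)=\frac{(t+r+|z-x_0|)^2}{rt},\qquad\omega(B)=Hf(t/r)\lambda(B)^{\alpha/4}.
\]
Since $f(ss')\le f(s)f(s')$, any other cube $B'=\La_{t'}(z')$ satisfies
\begin{equation}\label{ratio}
\frac{\omega(B')}{\omega(B)}\le f\Big(\frac{t'}t\Big)\Big(\frac t{t'}\Big)^{\alpha/4}\Big(1+\frac{t'+|z'-z|}t\Big)^{\alpha/2}.
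\end{equation}
Call $B$ \emph{admissible} if $t$ is a scale, $z\in(1\vee\frac t4)\Z^d$, and either $t=1$ or $|z-x_0|\ge2t$. At most $Cl^{d+1}$ admissible cubes have $\lambda(B)\le l$. Given $\eps\in(0,1)$, we say that $B$ \emph{passes} if
\begin{equation}\label{test}
\|u_B[P]-T_BP\|_B\le\eps\big(\omega(B)+\lambda(B)^{-1}\|P-h\|_B\big)
\end{equation}
for every polynomial $P$ of degree at most two. This depends only on $\xi_x$ for $x\in B^\circ$.

\begin{lemma}\label{pass}
Let $B$ have radius $t$, and suppose that $\|Z_t\|_p\le C_p\theta Hf(t/r)$ for all $p$, where $\theta\le1$. Then for every $q$,
\[
\PP(B\text{ fails})\le C(q,\eps)\,\theta\lambda(B)^{-q}.
\]
\end{lemma}

\pf
Write $\omega,\lambda$ for $\omega(B),\lambda(B)$ and put $\mu=\eps\omega/8$. Consider the net of those $P$ for which $P-h$, as a polynomial in $(x-z)/t$, has coefficients in $(\mu/10)\Z$. On $B$, any $P$ lies between two members of the net that are within $2\mu$ of it. By monotonicity it is enough that \eqref{test} holds on the net with $\eps/2$ in place of $\eps$. At most $(C2^i\lambda/\eps)^{10}$ members satisfy $\|P-h\|_B\le2^i\lambda\omega$. By Lemma \ref{basic}(c), the probability of failure is therefore at most
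\[
\sum_{i\ge0}(C2^i\lambda/\eps)^{10}\,\PP(Z_t>2^{i-2}\eps\omega)\le\sum_{i\ge0}(C2^i\lambda/\eps)^{10}\Big(\frac{4C_p\theta}{2^i\eps\lambda^{\alpha/4}}\Big)^p.
\]
Take $p$ large.
\qed

We shall pass to limits in \eqref{test} in the following way. Consider a sequence of supersolutions $u$ and rescalings $(u(z+ty)-b)/a$ with $t\to\infty$. Let $U$ be their lower relaxed limit, that is, $U(y)$ is the lower limit along the sequence and along $y'\to y$. Suppose that $U>-\infty$ on an open set $\Omega$. Suppose also that, for each $y\in\Omega$ and each small $\beta$, there are eventually passing cubes $B$ of radius comparable to $\beta t$ with $z+ty$ in their middle half, for which the right side of \eqref{test} is $o(a)$ whenever $\|P-b\|_B=O(a)$. Then
\begin{equation}\label{visc}
U\text{ is superharmonic in }\Omega.
\end{equation}
To see this, let a quadratic polynomial with positive Laplacian touch $U$ from below at $y$, and let $P$ be the same polynomial in the original variables. Then $u\ge P-o(a)$ on $\partial B$. Comparison and \eqref{test} give $u\ge T_BP-o(a)\ge P+c\beta^2a$ on the middle half of $B$, which contradicts the contact at $y$.

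For pinned states the argument also works from above, so a locally uniform limit is harmonic. If $t$ stays bounded, we use cubes of radius one and a polynomial agreeing with $u$ at the centre and its $2d$ neighbours. The limit is then discrete harmonic. We also recall that, as $d\ge2$, a point is removable for continuous harmonic functions, and for superharmonic functions that are continuous at that point.

\begin{lemma}\label{holder}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $\La$ be a cube and extend $u=u_\La[0]$ by zero to $\Z^d$. Suppose that all admissible cubes in $\La$ pass, and that on $\La_{8r}(x_0)$ we have $\min u\le h+2H$ and $\max u\ge h-2H$. Then $\osc_Bu\le\delta\omega(B)$ for every cube $B$.
\end{lemma}

\pf
Otherwise there is a sequence with $\eps\to0$ and $N:=\max_B\osc_Bu/\omega(B)\ge\delta$. Let $B=\La_t(z)$ attain the maximum, put $a=N\omega(B)$, and consider $(u(z+ty)-u(z))/a$. By \eqref{ratio} these functions are locally uniformly H\"older continuous and are bounded by $C(1+|y|)^{1-3\alpha/4}$. They converge to a function $U$ on $\R^d$, or on $t^{-1}\Z^d$ if $t$ stays bounded. Its oscillation on the unit cube is one.

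Let $T=t+r+|z-x_0|$. Applying \eqref{ratio} to $\La_{8T}(x_0)$, and using $T/t\le\lambda(B)$ and $H\le\lambda(B)\omega(B)$, we get
\[
|u(z)-h|\le2H+N\omega(\La_{8T}(x_0))\le C(\delta)\lambda(B)a.
\]
Cubes of radius comparable to $t$ at distance $O(t)$ from $z$ have $\lambda$ and $\omega$ comparable to those of $B$. So for them the right side of \eqref{test} is $O(\eps a)$ when $\|P-u(z)\|=O(a)$. Thus $U$ is harmonic in the interior $\Omega$ of the limit of the rescaled $\La$, the limit of $x_0$ being removable.

If $\Omega$ is the whole space, $U$ is constant by Liouville's theorem. If not, $\Omega$ lies in a half-space and $U$ is constant outside $\Omega$. Since $U$ grows with a power less than one, it is constant by the Phragm\'en--Lindel\"of theorem. Both cases are contradictory.
\qed

Lemmas \ref{pass} and \ref{holder} give tightness. Suppose that along a sequence with $r\to\infty$ we have $\|Z_t\|_p\le C_pw(t/r)^\alpha$ for all scales $t\le r$ and all $p$, where $w>0$ is a number. Use the frame in which $x_0$ is a corner of $\La_r$, $h=0$ and $H=w/\theta$. All admissible cubes in $\La_r$ pass with probability at least $1-C\theta$. Hence
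\begin{equation}\label{tight}
u_r(r\,\cdot)/w\ \text{ is tight in }C([-1,1]^d)\text{, and its norm has bounded moments.}
\end{equation}

\begin{lemma}\label{harnack}
There are $\eps>0$ and $C$ with the following property. Let $u$ be a pinned state on $\La_r(x_0)$, and suppose that all admissible cubes in $\La_r(x_0)$ pass. If $h-2H\le u\le h+r^8H$ and $u(x_0)\le h+H$, then
\[
\osc_{\La_t(x_0)}u\le CH(t/r)^{\alpha/2},\qquad1\le t\le r/2.
\]
\end{lemma}

\pf
Let $A\ge9$ be a large constant and $l(z)=r-|z-x_0|$. For $B=\La_t(z)$ with $2t\le l(z)$ put
\[
\tilde\omega(B)=H(t/r)^{\alpha/2}(r/l(z))^A,
\]
and let $N$ be the maximum of $\osc_Bu/\tilde\omega(B)$ over these cubes. We must exclude a sequence with $\eps\to0$ and $N\to\infty$. Moving from a site $z$ with $l(z)\ge2$ towards $x_0$ in steps of length $\lfloor l/2\rfloor$ gives
\begin{equation}\label{chain}
|u(z)-h|\le CNH(r/l(z))^A.
\end{equation}
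Since $r/t\le\lambda(B)\le9r/t$, the right side of \eqref{test} is $O(\eps N\tilde\omega(B))$ when $\|P-u(z)\|_B=O(N\tilde\omega(B))$. So the limits below are harmonic.

Let $B=\La_t(z)$ attain $N$, and put $a=N\tilde\omega(B)$ and $l=l(z)$. The upper bound on $u$ gives $N\le Cl^9$, so $l\to\infty$. If $t/l\to0$, then $(u(z+ty)-u(z))/a$ tends to a nonconstant entire harmonic function of growth $|y|^{\alpha/2}$, which is impossible.

Otherwise $t$ is comparable to $l$. Then $(u(z+ly)-h+2H)/a$ tends to a nonconstant harmonic function $U\ge0$ on the limit of the rescaled open cube, and so $U>0$. If $l$ is comparable to $r$, then $U$ vanishes at the limit of $x_0$, a contradiction. If $l/r\to0$, the domain contains a ray $\{je:j\ge0\}$ pointing towards $x_0$, and $je$ is at distance $1+j$ from its boundary. By \eqref{chain}, $U(je)\le Cj^{\alpha/2-A}$; here we use that the chain from $z+lje$ in fact gives the bound \eqref{chain} with the additional factor $(l(z+lje)/r)^{\alpha/2}$, apart from the term $|u(x_0)-h|=o(a)$. Harnack's inequality gives $U(je)\ge cj^{-C_d}U(0)$, with $C_d$ depending only on $d$. This is a contradiction for $A>C_d+1$.
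\qed

The last lemma of this section relates $Z_t$ to the width. Let $F_t$ be a force that minimizes $\E Z_t$, and let $V(t)$ be the minimum. It exists by Lemma \ref{basic}(c).

\begin{lemma}\label{centre}
Suppose that $\sigma(t)\le w(t)$ for all scales $t\le L$, where $w(t)/t^\alpha$ is nondecreasing and $w(t)/t$ is nonincreasing. Then at the force $F=F_L$ we have $\|Z_t\|_p\le C_pw(t)$ for these $t$ and all $p$.
\end{lemma}

\pf
At the force $F_{2t}$ we have $Z_{2t}\le4V(2t)$ with probability at least $3/4$. Comparing $u_{2t}$ with $u_{\La_t}[\pm4V(2t)]$ shows that each of the events $\pm u_t(0)\le8V(2t)$ has probability at least $3/4$. At the force $F_t$ we have $|u_t(0)|\le4V(t)$ with probability at least $3/4$. By Lemma \ref{basic}(c),
\[
|F_t-F_{2t}|\le Ct^{-2}(V(t)+V(2t)).
\]
Let $\Theta=\max_{t\le L}V(t)/w(t)$. Summing the last inequality shows that for each scale $r\le L$, at the force $F_r$, we have $\E Z_t\le C\Theta w(t)$ for $t\le r$. By Lemma \ref{mom} it remains to bound $\Theta$.

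Suppose that $\Theta\to\infty$ along a sequence. Let $r$ attain the maximum and take $F=F_r$. Then $r\to\infty$, since $\sigma>0$. By Lemma \ref{mom} and \eqref{tight}, $u_r(r\,\cdot)/V(r)$ and $u_{r/2}(r\,\cdot)/V(r)$ converge in law to continuous functions $U$ and $U'$. They are deterministic, because $\sigma(r)$ and $\sigma(r/2)$ are at most $V(r)/\Theta$.

For $|z|<1/2$, compare $u_r$ on the cube of radius $r/2$ around $rz$ with the pinned states whose boundary values are $V(r)(U(\cdot/r)\pm\delta)$, and let $\delta\to0$. Lemma \ref{basic}(c) shows that $U(z+\cdot)-U'$ is harmonic in $(-1/2,1/2)^d$. Thus the distribution $\Delta U$ is locally translation invariant, hence constant. As $U$ vanishes on the boundary, it is a multiple of the limit of $r^{-2}\tau_{\La_r}(r\,\cdot)$. A suitable change of force then makes $\E Z_r=o(V(r))$, contrary to the definition of $V(r)$.
\qed

\section{Proof of Theorem \ref{t3}}

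In this section $L$ is a large scale and $F=F_L$. For a regular scale $\rho$, Lemma \ref{centre} gives
\begin{equation}\label{zreg}
\|Z_t\|_p\le C_p\sigma(\rho)f(t/\rho),\qquad t\le L.
\end{equation}
Moreover, $\rho$ and $L/\rho$ tend to infinity with $L$. So does $\sigma(\rho)$, by \eqref{reg} with $t=1$. Given $x_0$, put
\[
A_j=\{x\in\La_L:2^{j-1}\le|x-x_0|<2^{j+2}\},\qquad A_{k,J}=\bigcup_{|j-k|\le J}A_j,
\]
where $j\ge0$. The main step is to show that the columns at a regular distance from $x_0$ can forbid a height at $x_0$.

\begin{proposition}\label{forbid}
There are a scale $K$ and constants $c_1,C>0$ with the following property. Let $\rho$ be regular, $2^k=K\rho$, $x_0\in\La_{L/2}$, $h\in\R$ and $J\ge3$. Then there are events $E_k\in\mathcal F(A_{k,J})$ and $N_{k,j}\in\mathcal F(A_j)$ such that
\[
\PP(E_k)\ge c_1,\qquad\PP(N_{k,j})\le Ce^{-3|j-k|},
\]
and the event $E_k^*=E_k\setminus\bigcup_{|j-k|>J}N_{k,j}$ satisfies
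\begin{equation}\label{excl}
\PP\big(E_k^*\cap\{|u_L(x_0)-h|\le2\}\big)\le L^{-200}.
\end{equation}
\end{proposition}

Note that $c_1$ does not depend on $J$. Three lemmas prepare the proof.

\begin{lemma}\label{bump}
There is $a>0$ such that, for $L\ge1/a$ and every regular $\rho$, we can find a scale $s\in[a\rho,\rho/a]$ and a cube $I\subset\La_s$ of radius at least $as$ with
\[
\PP\big(u_s\ge a\sigma(\rho)\text{ on }I\big)\ge a.
\]
\end{lemma}

\pf
Suppose that this fails along a sequence with $a\to0$. By \eqref{zreg} and \eqref{tight}, for each $K=2^j$, $j\in\Z$, the functions $u_{K\rho}(\rho\,\cdot)/\sigma(\rho)$ converge in law to a continuous random function $U_K$ on $[-K,K]^d$. We have $U_K\le0$ almost surely. Otherwise $U_K$ would exceed a positive constant on some fixed small cube with positive probability, contrary to our assumption.

By Lemma \ref{basic}(b,c) it follows that, almost surely, $U_K$ lies below the harmonic extension of $P$ on a cube whenever $U_K<P$ on its boundary. This holds simultaneously for all cubes with dyadic radius and rational centre and all rational quadratic polynomials $P$. Hence $U_K$ is subharmonic. By the normalization and the moment bounds, $U_1$ is not almost surely zero. The strong maximum principle then gives $b>0$ such that eventually
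\begin{equation}\label{dip}
\PP\big(u_\rho\le-3b\sigma(\rho)\text{ on }\La_{\rho/2}\big)\ge b.
\end{equation}

Let $K$ be large and $m=\lfloor(\log K)^2\rfloor$. With probability at least $1/2$ we have $|U_K|\le CK^{1-\alpha}$. On this event Caccioppoli's inequality gives $\int_{|y|\le K/2}|\nabla U_K|^2\le CK^{d-2\alpha}$. By Poincar\'e's inequality there are then a cube $R$ of side $m$ with integer vertices and a number $v\in[-CK,0]$ such that
\[
\int_R|U_K-v|^2\le Cm^{d+2}K^{-2\alpha}.
\]
The right side tends to zero as $K\to\infty$. By the mean value inequality, $U_K<v+b$ at all points of $R$ at distance at least one from its boundary. In that region choose, by a fixed rule, $\lfloor m/4\rfloor$ disjoint cubes of radius one. Take $v'\in b\Z$ with $v+b\le v'<v+2b$. On each chosen cube $U_K<v'$, while $U_K>v'-3b$ somewhere in its middle half.

The existence of such $R$ and $v'$ is an open condition on $U_K$. So it eventually has probability at least $1/3$ for the rescaled $u_{K\rho}$. For fixed $R$ and $v'$ it implies, by comparison, that on none of the corresponding lattice cubes $B$ is $u_B[v'\sigma(\rho)]\le(v'-3b)\sigma(\rho)$ throughout the middle half. Independence and \eqref{dip} give
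\[
1/3\le C(b)K^{d+1}(1-b)^{\lfloor m/4\rfloor},
\]
which is false for large $K$.
\qed

For a frame $(x_0,h,r,H)$ let $x_1=x_0+4re_1$, where $e_1$ is the first coordinate vector. For $M>0$ let $S_M$ be the following property of the environment:
\begin{center}
every supersolution $v\ge h-H$ on $\La_r(x_1)$ satisfies $v\ge h+MH$ on $\La_{r/4}(x_1)$.
\end{center}
It is decreasing in $\xi$, and it depends only on $\xi_x(y)$ for $x\in\La_r(x_1)$ and $y\ge h-H$.

We shall use Pitt's theorem \cite{P}: decreasing events of a Gaussian vector with nonnegative covariances are positively correlated. It extends to universally measurable decreasing events of continuous Gaussian fields. Indeed, such an event is approximated from inside by the set of functions lying below some member of a compact set. That set is a decreasing limit of decreasing events involving finitely many values.

\begin{lemma}\label{weak}
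Given $M$, for every sufficiently large scale $K$ there is $c(K,M)>0$ such that $\PP(S_M)\ge c(K,M)$ whenever $\rho$ is regular, $r=K\rho$ and $H=K\sigma(\rho)$.
\end{lemma}

\pf
Take $a,s,I$ from Lemma \ref{bump} and write $\sigma=\sigma(\rho)$. Let $0\le\chi\le1$ be a smooth cutoff at scale $r$, equal to one on $\La_{r/4}(x_1)$ and supported in $\La_{r/2}(x_1)$. Put
\[
\varphi_i=h-H+\tfrac12ia\sigma\chi,\qquad0\le i\le i_0:=\lceil2(M+1)K/a\rceil.
\]
For large $K$, every cube $B$ of radius $s$ satisfies
\[
\|T_B\varphi_i-\varphi_i\|_B\le C(M+1)Hs^2/r^2\le C(M+1)\sigma/(a^2K)\le a\sigma/2.
\]
Cover $\La_{r/2}(x_1)$ by at most $C(K/a^2)^d$ translates $I'$ of $I$. The corresponding translates $B$ of $\La_s$ lie in $\La_r(x_1)$. Each event
\[
u_B[\varphi_i]\ge T_B\varphi_i+a\sigma\quad\text{on }I'
\]
is decreasing and has probability at least $a$. So all of them hold with probability at least $c(K,M)$. In that case a supersolution $v\ge\varphi_i$ satisfies $v\ge\varphi_i+a\sigma/2$ on the support of $\chi$, and hence $v\ge\varphi_{i+1}$. Therefore $v\ge\varphi_0$ implies $v\ge\varphi_{i_0}$, which gives $S_M$.
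\qed

The next lemma says that $S_M$ forces a jump. Either the interface stays below the weak region, or it enters the region and is carried past the height $h$.

\begin{lemma}\label{jump}
There are $M$ and $\eps>0$ with the following property. Let $r,H\ge1/\eps$ and $\La_{8r}(x_0)\subset\La_L$. Let $\xi\le\tilde\xi$ be environments that agree outside
\[
Y=\{(x,y):x\in\La_r(x_1),\ y\ge h-H-1\}.
\]
Suppose that $\xi$ satisfies $S_M$ and that all admissible cubes in $\La_L$ pass for $\tilde\xi$. If the pinned state $u=u_L$ of $\xi$ satisfies $u\le h+r^8H$, then $|u(x_0)-h|>H/2$.
\end{lemma}

\pf
Choose $M$ so that every superharmonic function $U\ge-1$ on $(-8,8)^d$ with $U\ge M$ on $\{|y-4e_1|<1/4\}$ has $U(0)\ge1$. Suppose that $|u(x_0)-h|\le H/2$ along a sequence with $\eps\to0$. Let $\tilde u\le u$ be the pinned state of $\tilde\xi$.

The graph of $\tilde u$ meets $Y$. If it did not, $\tilde u$ would be a supersolution for $\xi$, so that $\tilde u=u$. Lemma \ref{holder} would then give $\tilde u\ge h-H/2-o(H)$ on $\La_{8r}(x_0)$, and the graph would meet $Y$ after all.

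Since also $\tilde u(x_0)\le h+H/2$, Lemma \ref{holder} applies to $\tilde u$. It gives $u\ge\tilde u\ge h-H-o(H)$ on $\La_{8r}(x_0)$. Let $U\ge-1$ be the minimum of $M+1$ and the lower relaxed limit of $(u(x_0+ry)-h)/H$ on $(-8,8)^d$. As $u$ is a supersolution for $\tilde\xi$, \eqref{visc} shows that $U$ is superharmonic away from $0$. The two environments agree on $\La_r(x_0)$, so by Lemma \ref{harnack} the function $U$ is continuous at $0$ and $|U(0)|\le1/2$. Thus $U$ is superharmonic in the whole cube.

By the strong minimum principle $U>-1$. By lower semicontinuity it is bounded away from $-1$ on $\{|y-4e_1|\le1\}$. Hence eventually $u\ge h-H$ on $\La_r(x_1)$. Now $S_M$ gives $U\ge M$ on $\{|y-4e_1|<1/4\}$, and so $U(0)\ge1$. This is a contradiction.
\qed

\noindent{\it Proof of Proposition \ref{forbid}.}
Take $M$ and $\eps$ from Lemma \ref{jump}, and use the frame with $r=K\rho$ and $H=K\sigma(\rho)$. By \eqref{zreg}, Lemma \ref{pass} applies with $\theta=K^{-\alpha}$. Fix $K$ so large that Lemma \ref{weak} holds and all admissible cubes in $\La_L$ pass with probability at least $1/2$.

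Say that an admissible cube in $\La_L$ with centre $z$ has index $j$ if $2^j\le|z-x_0|<2^{j+1}$. Then $B^\circ\subset A_j$ and $\lambda(B)\ge c2^{|j-k|}$. The only admissible cube without an index is $\La_1(x_0)$. Let $N_{k,j}$ be the event that some cube of index $j$ fails. Its probability is bounded as stated, by Lemma \ref{pass}.

Write $\xi=\xi^{\rm in}+\xi^{\rm out}$, where $\xi^{\rm in}$ is the contribution of $dW_x(s)$ for $(x,s)\in Y$. The two fields are independent, and $\xi^{\rm in}$ has nonnegative covariances and vanishes outside $Y$. The event $S_M$ depends only on $\xi^{\rm in}$. Let $E_k$ be the event that $S_M$ holds and that there is an environment $\tilde\xi\ge\xi$, equal to $\xi$ outside $Y$, for which all cubes of index $j$ with $|j-k|\le J$ pass. This is an analytic set, and it belongs to $\mathcal F(A_{k,J})$.

For fixed $\xi^{\rm out}$ the existence of $\tilde\xi$ is a decreasing event in $\xi^{\rm in}$. Its probability is at least $1/2$, since we may try $\tilde\xi=\xi$. Pitt's theorem gives $\PP(E_k)\ge\PP(S_M)/2\ge c_1$.

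Cubes of index $j$ with $|j-k|>J$ do not involve the columns in $\La_r(x_1)$, so they pass for $\tilde\xi$ if they pass for $\xi$. The same holds for $\La_1(x_0)$. By Lemma \ref{jump}, the event in \eqref{excl} therefore requires that $\La_1(x_0)$ fails or that $2Z_L+2>r^8H$. Since $\lambda(\La_1(x_0))\ge r\ge L^{1/2}$, Lemma \ref{pass} and \eqref{zreg} show that both have probability smaller than any power of $1/L$.
\qed

\noindent{\it Proof of Theorem \ref{t3}.}
Write $D=D(L)$ and $w=DL^{\zeta_0}$. Lemma \ref{centre}, applied to the function $Dt^{\zeta_0}$, gives $\|Z_L\|_p\le C_pw$. Let
\[
X=\frac1{|\La_L|}\sum_{x\in\La_L}u_L(x),
\]
so that $\Var X\le\sigma(L)^2$. For $x\in\La_{L/2}$ and $h\in\Z$ define
\[
\gamma_{x,h}=W_x(h+1)-W_x(h),\qquad g_{x,h}=-\E\big[X\gamma_{x,h}\,\big|\,\mathcal F(\La_L\setminus\{x\})\big],\qquad m_{x,h}=\E g_{x,h}.
\]
We regard each column as given by its increments $\gamma_{x,h}$ and the independent bridges between consecutive integers. Raising $\gamma_{x,h}$ raises $\xi_x$ on $[h,h+2]$ and changes nothing else. So $X$ is nonincreasing in $\gamma_{x,h}$, and $g_{x,h}\ge0$. We shall use the following consequence of minimality: if two environments agree on the graphs of both of their pinned states, then these states coincide. The proof has three steps.

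{\bf Step 1.} We show that for $R=CD^2L^{\zeta_0}$, with $C$ large,
\begin{equation}\label{mass}
\sum_{x\in\La_{L/2}}\sum_{|h|<R}m_{x,h}\ge cL^2.
\end{equation}
Fix $x$. Let $\phi_N(t)$ be the mean of $X$ when $t$ is added to $\gamma_{x,h}$ for all $|h|\le N$. Then $\phi_N'(0)=-\sum_{|h|\le N}m_{x,h}$. For fixed $L$ and $|t|\le1$, differentiating the Gaussian density gives $\phi_N''(t)=O(N)$, and the moment bounds give $\phi_N(t)-\phi_\infty(t)=O(N^{-3})$. By Lemma \ref{basic}(c), $\phi_\infty$ is affine with slope $-\tau_{\La_L}(x)|\La_L|^{-1}\int\kappa$. Taking $t=N^{-2}$ and letting $N\to\infty$, we obtain
\[
\sum_{h\in\Z}m_{x,h}=\frac{\tau_{\La_L}(x)}{|\La_L|}\int\kappa\ge cL^{2-d}.
\]

Now let $X'$ be obtained by resampling all $\gamma_{x,h}$ with $x\in\La_{L/2}$ and $R'\le|h|<2R'$. Then $X'=X$ unless one of the two states has norm at least $R'-2$. So $\|X-X'\|_2\le Cw^3/R'^2$ for $R'\ge R$. As $X'$ is independent of the variables that were replaced, the Cauchy--Schwarz inequality gives
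\[
\sum_x\sum_{R'\le|h|<2R'}m_{x,h}\le C(L^dR')^{1/2}\|X-X'\|_2\le CL^2(D^2L^{\zeta_0}/R')^{3/2}.
\]
Here we used $d+3\zeta_0=4$. Summing over $R'=R,2R,4R,\dots$ proves \eqref{mass}.

Since $D\le L$, \eqref{mass} remains true when the sum is restricted to the set $\mathcal P$ of pairs with $m_{x,h}\ge L^{-10}$. It follows that
\begin{equation}\label{sq}
\sum_{\mathcal P}m_{x,h}^2\ge\frac{cL^4}{L^dR}\ge\frac{cL^{2\zeta_0}}{D^2}.
\end{equation}

{\bf Step 2.} For $(x,h)\in\mathcal P$ define a probability measure by $d\Q=(g_{x,h}/m_{x,h})\,d\PP$. For $S\subset\La_L\setminus\{x\}$ let $\Ent(S)$ be the relative entropy of $\Q$ with respect to $\PP$ on $\mathcal F(S)$. It is increasing in $S$. It is superadditive over disjoint sets, because $\PP$ is a product measure.

Given a total order on $\La_L$, let $S_x$ be the set of sites preceding $x$. The subspaces $\gamma_{x,h}L^2(\mathcal F(S_x))$ are orthogonal to each other and to the constants. By the inequalities of Bessel and Jensen,
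\[
\Var X\ge\sum_{\mathcal P}\E\big[\E[g_{x,h}|\mathcal F(S_x)]^2\big]\ge\sum_{\mathcal P}m_{x,h}^2\exp\Ent(S_x),
\]
where $\Ent$ refers to the pair $(x,h)$.

We choose the order at random. Take the nested partitions of $\Z^d$ into dyadic blocks of sides $1,2,\dots,L^2$, and translate them by a uniform vector of $\{1,\dots,L^2\}^d$. Order the largest blocks in any way. Order the $2^d$ children of each block uniformly and independently. Let $\mathcal E_{x,h}$ be the mean of $\Ent(S_x)$ over the order. Then
\begin{equation}\label{var}
\Var X\ge\sum_{\mathcal P}m_{x,h}^2\exp\mathcal E_{x,h}.
\end{equation}

Fix $J\ge0$ and centre the annuli at $x$. With probability at least $2^{-d}$, the block of side $2^{k+J+4}$ containing $x$ contains $A_{k,J}$. Independently, with probability at least $2^{-d(2J+5)}$, the block of side $1\vee2^{k-J-1}$ containing $x$ comes last in it. In that case $A_{k,J}\subset S_x$. The sets $A_{k,J}$ are disjoint when $k$ runs over a residue class modulo $2J+3$. Superadditivity therefore gives
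\begin{equation}\label{shear}
\sum_k\Ent(A_{k,J})\le C_J\,\mathcal E_{x,h},\qquad\sum_j\Ent(A_j)\le C\,\mathcal E_{x,h},
\end{equation}
the second inequality being the case $J=0$.

{\bf Step 3.} We show that $\mathcal E_{x,h}\ge cn-C$ for every $(x,h)\in\mathcal P$. Apply Proposition \ref{forbid} with $x_0=x$, and let $\mathcal K$ be the set of the $n$ values of $k$ that occur.

Let $X'$ be obtained by resampling $\gamma_{x,h}$ alone. The event $E_k^*$ does not depend on this variable. If $X\ne X'$, one of the two states has its value at $x$ in $[h,h+2]$. So by \eqref{excl},
\begin{equation}\label{small}
\Q(E_k^*)\le L^{10}\|(X-X')1_{E_k^*}\|_2\le CL^{10}wL^{-50}\le L^{-1}.
\end{equation}

Let $\nu_j$ be the number of $k\in\mathcal K$ with $|j-k|>J$ for which $N_{k,j}$ occurs. It is at most twice the largest of these values $|j-k|$. Hence
\[
\sum_j\log\E e^{\nu_j}\le\sum_{k\in\mathcal K}\ \sum_{j:|j-k|>J}e^{2|j-k|}\PP(N_{k,j})\le Cne^{-J}.
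\]
The entropy inequality gives $\int\nu_j\,d\Q\le\Ent(A_j)+\log\E e^{\nu_j}$. Together with \eqref{shear} and \eqref{small}, this yields
\[
\sum_{k\in\mathcal K}\Q(E_k)\le1+\sum_j\int\nu_j\,d\Q\le1+C\mathcal E_{x,h}+Cne^{-J}.
\]
On the other hand, Pinsker's inequality gives
\[
\Q(E_k)\ge c_1-\sqrt{\Ent(A_{k,J})/2}\ge c_1/2-\Ent(A_{k,J})/c_1.
\]
Fix $J$ with $Ce^{-J}\le c_1/4$. Summing over $k\in\mathcal K$ and using \eqref{shear}, we get $c_1n/4\le1+C\mathcal E_{x,h}$, as claimed.

By \eqref{sq} and \eqref{var} we conclude that $\sigma(L)^2\ge ce^{cn}L^{2\zeta_0}/D^2$.
\qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\noindent{\it Proof of Theorem \ref{t2}.}
Write $D=D(L)$. We may assume that $D\le L^{1/200}$. Since $\sigma(L)\le DL^{\zeta_0}$, Theorem \ref{t3} gives
\begin{equation}\label{fin}
D^2\ge ce^{cn}.
\end{equation}
Applied at smaller scales, it also gives
\begin{equation}\label{flory}
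\sigma(r)\ge cr^{\zeta_0}/D\qquad\text{for all scales }r\in[L^{1/2},L].
\end{equation}

(i) Take $\alpha=1/4$ and $C_0=1$. For a scale $r\in[L^{1/2},L^{3/4}]$ let $\rho$ maximize
\[
\sigma(t)\,t^{-\zeta_0}\Big(\frac tr\vee\frac rt\Big)^{-1/12}
\]
over the scales $t\le L$. By \eqref{flory}, $|\log(\rho/r)|\le C\log(2D)$. As $1/3\le\zeta_0\le2/3$, maximality gives
\[
\sigma(t)\le\sigma(\rho)\Big(\frac t\rho\Big)^{\zeta_0}\Big(\frac t\rho\vee\frac\rho t\Big)^{1/12}\le\sigma(\rho)f(t/\rho),\qquad t\le L.
\]
So every run of $C\log(2D)$ consecutive scales in $[L^{1/2},L^{3/4}]$ contains a regular one. Thus $n\ge c\log L/\log(2D)-1$, and \eqref{fin} gives $\log(2D)\ge c\sqrt{\log L}$ for large $L$.

(ii) Choose $\alpha\le1/4$ with $1-\alpha>\zeta$, and $C_0$ such that $\sigma(R)\le C_0(R/r)^{1-\alpha}\sigma(r)$ for all scales $r\le R$. Let $M(r)=\max_{t\le r}\sigma(t)t^{-\alpha}$. Then $M(2r)\le2C_0M(r)$, and every scale in $[L^{1/2},L^{3/4}]$ at which $M$ increases is regular. Let $r_1$ and $r_2$ be the first and last scales in this interval. By \eqref{flory} and $\zeta_0-\alpha\ge1/12$,
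\[
\frac{M(r_2)}{M(r_1)}\ge\frac c{D^2}\Big(\frac{r_2}{r_1}\Big)^{\zeta_0-\alpha}\ge cL^{1/48-1/100}.
\]
Hence $n\ge c\log L$, and \eqref{fin} gives $D\ge L^c$ for large $L$.
\qed

\noindent{\it Proof of Theorem \ref{t1}.}
Since $\zeta_0<1$, we may assume that $\zeta<1$. By Theorem \ref{t2}(ii) there is $c>0$ such that $\sigma(r)\ge r^{\zeta_0+c}$ for infinitely many scales $r$. For every $a>\zeta$ we have $\sigma(r)\le C(a)r^a$ at all scales. Therefore $\zeta\ge\zeta_0+c$.
\qed

\end{document}
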